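\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{\indent\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\indent\sc Lemma}
\newtheorem{corollary}[theorem]{\indent\sc Corollary}
\newtheorem{proposition}[theorem]{\indent\sc Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{\indent\sc Definition}
\newtheorem{question}[theorem]{\indent\sc Question}
\newcommand{\delbar}{\overline{\partial}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dev}{{\rm dev}}

\begin{document}

\title[Serre's question in dimension ten]
{A non-Stein manifold of dimension ten with the Dolbeault cohomology of a point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Serre asked in 1953 whether a complex manifold $X$ with $H^q(X,\Omega_X^p)=0$ for all $p\geq 0$ and $q\geq 1$ must be Stein.
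We show that the answer is negative in every dimension $n\geq 10$.
The basic example is a flat affine complex manifold of dimension ten with the Dolbeault cohomology of a point.
It is an infinite chain of pieces built from the toroidal group of a cubic field.
Small divisor estimates reduce the cohomology of each piece to that of a graph manifold or of a torus.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a complex manifold and $\Omega_X^p$ be the sheaf of holomorphic $p$-forms on $X$.
If $X$ is Stein, then Cartan's Theorem B shows that the Dolbeault cohomology group $H^{p,q}(X)\cong H^q(X,\Omega_X^p)$ vanishes for $q\geq 1$.
This paper is concerned with the converse.

\begin{definition}
We call $X$ {\it Dolbeault acyclic} if $H^{p,q}(X)=0$ for all $p\geq 0$ and $q\geq 1$.
\end{definition}

Serre \cite{Se} asked whether every Dolbeault acyclic manifold is Stein (see also the introductions of \cite{Z1} and \cite{Z2}).
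The answer is affirmative for open subsets of Stein manifolds, where the case $p=0$ of the hypothesis is already enough \cite{L}.
Peternell \cite{Pe} studied the question, in particular for surfaces, and raised its algebraic counterpart.
Mohan Kumar \cite{MK} classified the smooth algebraic surfaces whose higher algebraic Hodge cohomology vanishes, and Zhang \cite{Z1} \cite{Z2} obtained structure theorems and affineness criteria in higher dimensions.
The algebraic condition does not imply affineness. For the analytic question, we know of no counterexample in the literature.
Our main result is the following.

\begin{theorem}\label{thm:main}
There exists a connected complex manifold $X$ of dimension $10$ with the following properties:\\
$(i)$ $H^{0,0}(X)=\C$, and $H^{p,q}(X)=0$ for every $(p,q)\neq(0,0)$.\\
$(ii)$ $X$ has a holomorphic atlas whose transition maps are affine.
\end{theorem}

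Every holomorphic function on this manifold is constant, so it is not Stein. Taking products, we obtain:

\begin{corollary}\label{cor:main}
For every $n\geq 10$, there exists a connected Dolbeault acyclic manifold of dimension $n$ which is not Stein.
\end{corollary}

Let us outline the construction. We write $\C^{10}$ as a sum of five planes, called {\it blocks}.
On each piece of $X$, three or four of the blocks are divided by a lattice of rank three which comes from a cubic field.
Each block so divided contributes one real direction to a base manifold.
Under a non-resonance condition on the holonomy, the Dolbeault cohomology of the piece is determined by the topology of this base (Proposition \ref{prop:model}).
When three blocks are divided the base is a $3$-manifold, and Seifert manifolds allow us to change the holonomy of the other two blocks without changing the homology.
Releasing the first four blocks in turn, we make a given loop homologous to one with trivial holonomy, and then fill the latter by a disc.
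Repeating this gives an exhaustion $X_1\subset X_2\subset\cdots$ of $X$ such that $H^{p,q}(X_{k+6})\to H^{p,q}(X_k)$ is zero for $(p,q)\neq(0,0)$.

Several ingredients are classical.
The lattice and the action of units on it are those of Inoue \cite{I}, generalized by Oeljeklaus and Toma \cite{OT}.
The computation of the cohomology of toroidal groups by Fourier series is due to Vogt \cite{V} and Kazama \cite{K}; it was extended to domains in such groups by Otiman and Toma \cite{OtT}.
Small divisors in the normal directions of a submanifold were studied by Arnol'd \cite{A} and Ueda \cite{U}.
The idea of obtaining an acyclic space as a union of non-acyclic ones goes back to Whitehead \cite{W}.

In \S\ref{sec:prelim} we fix notation and state the results which we use.
In \S\ref{sec:model} we define the pieces and compute their cohomology.
Their bases are constructed in \S\ref{sec:base}.
Theorem \ref{thm:main} and Corollary \ref{cor:main} are proved in \S\ref{sec:proof}, and \S\ref{sec:disc} contains some remarks and questions.

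\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

Manifolds are Hausdorff and second countable, and $\widetilde D$ denotes the universal covering of $D$.
We write $H(U)$ for the algebra $\bigoplus_{p,q}H^{p,q}(U)$. The following notation is used throughout.
\begin{itemize}
\item $\varepsilon$ is a root of $t^3-t-1$. Its conjugates are $\rho>1$, $\zeta$ and $\overline\zeta$, so that $\rho|\zeta|^2=1$. The embeddings $\sigma_1,\sigma_2$ of $\Q(\varepsilon)$ send $\varepsilon$ to $\rho,\zeta$.
\item $V=\C^2$ has coordinates $(z_1,z_2)$, and $\Lambda=(\sigma_1,\sigma_2)(\Z[\varepsilon])$. This is a lattice in $\R\times\C\subset V$.
\item $G=V/\Lambda$, and $y={\rm Im}\,z_1\colon G\to\R$. The kernel of $y$ is the real $3$-torus $\mathbb{T}=(\R\times\C)/\Lambda$.
\item We fix a logarithm of $\zeta$ to define its rational powers. For $m\in\Q$ and a root of unity $u$, we set
\[
\langle m,u\rangle=u\cdot{\rm diag}(\rho^m,\zeta^m)\in{\rm GL}(V),
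\]
and call $m$ its {\it exponent} and $u$ its {\it phase}.
\item $A$ is the group of all $\langle m,u\rangle$. It is abelian and divisible. Its subgroup $A_0=\{\langle m,\pm1\rangle\mid m\in\Z\}$ preserves $\Lambda$, and hence acts on $G$. The element $\langle m,\pm1\rangle$ multiplies $y$ by $\pm\rho^m$.
\item $z_{j,1},z_{j,2}$ are the coordinates of the $j$-th block of $V^5$, and $y_j={\rm Im}\,z_{j,1}$.
\end{itemize}

\subsection{Some arithmetic facts}

\begin{lemma}\label{lem:mult}
Let $a_1,a_2,a_3\in\Q$. If $\rho^{a_1}\zeta^{a_2}\overline{\zeta^{a_3}}$ is a root of unity, then $a_1=a_2=a_3$, and the number is equal to $1$.
\end{lemma}

\begin{proof}
After taking a power we may assume that the $a_\nu$ are integers. Absolute values give $2a_1=a_2+a_3$.
The Galois group permutes the three roots transitively, so we also have $2a_2=a_1+a_3$. Thus the $a_\nu$ coincide. The last assertion follows from $\rho|\zeta|^2=1$.
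\end{proof}

We use the following standard consequence of the lower bounds for linear forms in logarithms.

\begin{theorem}[{Baker, Feldman; see \cite[Chapter 3]{B}}]\label{thm:baker}
For non-zero algebraic numbers $\gamma_1,\dots,\gamma_N$, there exists $C>0$ such that
$|\gamma_1^{k_1}\cdots\gamma_N^{k_N}-1|\geq(2+|k|)^{-C}$
for every $k\in\Z^N$ for which the left hand side is non-zero.
\end{theorem}

\subsection{Developing maps}

Let $M$ be a connected real $n$-manifold, and let $E\to M$ be the flat bundle of a representation $\pi_1(M)\to{\rm GL}_n(\R)$.
A {\it developing map} is an equivariant immersion $\widetilde M\to\R^n$. Its differential is a bundle isomorphism $TM\to E$.

\begin{theorem}[{Smale, Hirsch, Po\'enaru; see \cite{H} \cite{Po} \cite{Ph}}]\label{thm:imm}
Assume that $M$ is compact and is obtained from a compact, possibly empty, submanifold $M_0$ of codimension $0$ by attaching handles of index less than $n$.
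Let $F\colon TM\to E$ be an isomorphism which, near $M_0$, is the differential of a given equivariant immersion.
Then this immersion extends from $M_0$ to a developing map of $M$ whose differential is homotopic to $F$ through isomorphisms.
\end{theorem}

The theorem is usually stated for the trivial representation. It is proved one handle at a time, and the flat bundle $E$ is trivial on each handle, so the form above follows.

\subsection{Cohomology of a chain of open sets}

\begin{lemma}\label{lem:chain}
Let a complex manifold $X$ be the union of open sets $O_1,O_2,\dots$ with $O_k\cap O_l=\emptyset$ for $|k-l|\geq2$.
Assume that each $H(O_k)$ is finite dimensional, and that each restriction $H(O_k)\to H(O_k\cap O_{k+1})$ is bijective.
Then $H(X)\cong\varprojlim H(O_k)$, where the transition maps are
\[
H(O_{k+1})\to H(O_k\cap O_{k+1})\cong H(O_k).
\]
\end{lemma}

\begin{proof}
Set $Y_k=O_1\cup\dots\cup O_k$. By induction, the Mayer--Vietoris sequence shows that $H(Y_k)\to H(O_k)$ is bijective.
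Under these bijections, the restriction $H(Y_{k+1})\to H(Y_k)$ is the stated transition map.
In the exact sequence
\[
0\to{\varprojlim}^1H^{p,q-1}(Y_k)\to H^{p,q}(X)\to\varprojlim H^{p,q}(Y_k)\to0
\]
of an increasing open cover, the first term vanishes by finite dimensionality.
\end{proof}

\section{Models and their Dolbeault cohomology}\label{sec:model}

\subsection{Definition of the models}

For $J\subset\{1,2,3,4\}$, set $J'=\{1,\dots,5\}\setminus J$ and
\[
\Gamma_J=A_0^J\times\bigl(A^{J'}\rtimes\mathfrak{S}(J')\bigr),
\]
where $\mathfrak{S}(J')$ permutes the blocks indexed by $J'$.
This group acts holomorphically on $G^J\times V^{J'}$ and linearly on $\R^J$. We call an element {\it diagonal} if its permutation is trivial.

Suppose that we are given the following data:
\begin{itemize}
\item a connected real manifold $D$ of dimension $|J|$, without boundary;
\item a homomorphism $h\colon\pi_1(D)\to\Gamma_J$, called the {\it holonomy};
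\item a developing map $\dev\colon\widetilde D\to\R^J$ for $h$;
\item {\it radii} $R_{j,\nu}$ ($j\in J'$, $\nu=1,2$), which are either smooth positive functions on $\widetilde D$ or all equal to $\infty$. We require that the polydiscs $\Delta_x=\{|z_{j,\nu}|<R_{j,\nu}(x)\}\subset V^{J'}$ satisfy $\Delta_{\gamma x}=h(\gamma)\Delta_x$.
\end{itemize}
The associated {\it model} is
\[
U=\{(x,g,z)\in\widetilde D\times G^J\times V^{J'}\mid y(g)=\dev(x),\ z\in\Delta_x\}\big/\pi_1(D).
\]
The map $(x,g,z)\mapsto(g,z)$ is a local diffeomorphism. It makes $U$ a complex manifold of dimension $10$ with an affine atlas.
The fibers of $U\to D$ are products of $\mathbb{T}^J$ and a polydisc.

By a {\it monomial} we mean the product of a monomial $z^\alpha$ in the coordinates of $V^{J'}$ and an exterior product of distinct forms among
\[
dz_{j,1},\ dz_{j,2}\quad(1\leq j\leq5),\qquad d\overline z_{j,2}\quad(j\in J).
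\]
The group $\Gamma_J$ permutes the monomials up to scalars. For $j\in J$ and $S\subset J$, set
\[
e_j=dz_{j,1}\wedge dz_{j,2}\wedge d\overline z_{j,2},\qquad e_S=\bigwedge_{j\in S}e_j.
\]
An element of $\Gamma_J$ multiplies $e_S$ by the product of its phases on the blocks in $S$, which is $\pm1$.
We denote by $\mathcal{L}_S$ the resulting complex local system of rank one on $D$.

\begin{definition}
A diagonal element of $\Gamma_J$ is {\it non-resonant} if it fixes no monomial other than the $e_S$.
\end{definition}

Let $D'\subset D$ be a connected open set with a smooth action of $\R/\Z$. The class $c$ of an orbit is central in $\pi_1(D')$.
The action lifts to a flow $\phi_t$ on $\widetilde{D'}$ which commutes with the deck transformations, and $\phi_1=c$.

\begin{definition}
We call $D'$ {\it good} if it has such an action for which $h(c)$ is diagonal and non-resonant, and
\begin{equation}\label{eq:adapted}
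R_{j,\nu}(\phi_tx)=|h(c)_{j,\nu}|^t\,R_{j,\nu}(x)
\end{equation}
holds. Here $h(c)_{j,\nu}$ is the factor by which $h(c)$ multiplies $z_{j,\nu}$.
\end{definition}

\subsection{Reduction to the base}

For a form $\beta$ of degree $r$ on $D$, let $\beta^{0,r}$ be the $(0,r)$-part of its pull-back to $U$.

\begin{proposition}\label{prop:model}
Assume that $D$ has a finite cover by good open sets, all of whose non-empty intersections are good.
Then the maps $\beta\mapsto\beta^{0,q-|S|}\wedge e_S$ induce an isomorphism
\[
\bigoplus_{S\subset J,\ 2|S|=p}H^{q-|S|}(D,\mathcal{L}_S)\ \cong\ H^{p,q}(U).
\]
\end{proposition}

\begin{proof}
We regard the Dolbeault complex of $U$ as a complex of sheaves on $D$.
All sheaves below are modules over the smooth functions on $D$. Hence a bounded complex of them which is locally exact is exact on global sections.

{\it Step 1: the torus directions.}
The holonomy acts on $\mathbb{T}^J$ by automorphisms, so averaging over $\mathbb{T}^J$ is a well-defined projection which commutes with $\delbar$.
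We claim that its kernel is locally exact. The characters of $\mathbb{T}$ are
\[
\exp\Bigl(2\pi\sqrt{-1}\bigl(\sigma_1(\kappa)\,{\rm Re}\,z_1+2\,{\rm Re}(\sigma_2(\kappa)z_2)\bigr)\Bigr),
\]
where $\kappa$ runs over the dual of $\Z[\varepsilon]$ for the trace form.
The operator $\partial/\partial\overline z_2$ multiplies this character by $2\pi\sqrt{-1}\,\overline{\sigma_2(\kappa)}$.
The norms of the $\kappa$ have bounded denominators, so $|\sigma_1(\kappa)||\sigma_2(\kappa)|^2$ is bounded below by a positive constant for $\kappa\neq0$.

Over a small open subset of $D$, expand a form in a Fourier series along $\mathbb{T}^J$.
For each non-zero mode $(\kappa_j)_{j\in J}$, take the first $j$ with $\kappa_j\neq0$, contract with $\partial/\partial\overline z_{j,2}$, and divide by $2\pi\sqrt{-1}\,\overline{\sigma_2(\kappa_j)}$.
The reciprocals of these divisors grow at most polynomially, so the result is again smooth. This is a contracting homotopy for $\delbar$, which proves the claim.

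{\it Step 2: the polydisc directions.}
The coefficients of an invariant form depend only on $(x,z)$.
Identify $d\overline z_{j,1}$ with $-2\sqrt{-1}\,dy_j$ for $j\in J$. Then $\delbar$ becomes $d_D+\delbar_z$, where $d_D$ is the exterior derivative in $x$.
Locally on $D$, the substitution $z\mapsto z/R(x)$ trivializes the family of polydiscs holomorphically on each fiber; nothing is needed if $R=\infty$.
By the Dolbeault lemma on a polydisc with smooth parameters, $\delbar_z$ is exact in positive degrees.
Therefore $H(U)$ is the cohomology of the complex $\mathcal{C}$ of $\pi_1(D)$-invariant series
\[
\sum_\mu f_\mu\wedge\mu,
\]
with differential $d_D$. Here $\mu$ runs over the monomials, and the $f_\mu$ are smooth forms on $\widetilde D$.
By Cauchy's estimates, the convergence condition is the following: for each $0<\theta<1$ and each $l$, locally uniformly in $x$,
\begin{equation}\label{eq:conv}
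|\nabla^lf_\mu(x)|\leq C\,(\theta R(x))^{-\alpha},
\end{equation}
where $z^\alpha$ is the function factor of $\mu$ and $C$ is independent of $\mu$.
If $R=\infty$, then $\theta R(x)$ is replaced by an arbitrary positive constant.

{\it Step 3: the circle directions.}
We have $\mathcal{C}=\mathcal{C}_0\oplus\mathcal{C}_1$, where $\mathcal{C}_0$ involves only the monomials $e_S$ and $\mathcal{C}_1$ only the others.
The cohomology of $\mathcal{C}_0$ is the left hand side of the assertion.
By the Mayer--Vietoris sequence, it remains to prove that $\mathcal{C}_1$ is exact over a good open set $D'$.

Write $h(c)^*\mu=\lambda_\mu^{-1}\mu$. Then $\lambda_\mu\neq1$ for the monomials in $\mathcal{C}_1$, and invariance gives $\phi_1^*f_\mu=\lambda_\mu f_\mu$.
Let $\xi$ be the generator of $\phi_t$, and set
\[
Kf_\mu=\frac{1}{\lambda_\mu-1}\int_0^1\phi_t^*(\iota_\xi f_\mu)\,dt.
\]
Cartan's formula gives $d_DK+Kd_D={\rm id}$.
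The operator $K$ preserves invariance, because $\phi_t$ commutes with the deck transformations and $h(c)$ commutes with $h(\pi_1(D'))$.

We check convergence. Up to bounded factors, $|\lambda_\mu|^{-1}$ is the modulus of the factor by which $h(c)$ multiplies $z^\alpha$.
Thus (\ref{eq:adapted}) and (\ref{eq:conv}) give
\[
|\nabla^lKf_\mu(x)|\leq C'\,\frac{\max(1,|\lambda_\mu|)}{|\lambda_\mu-1|}\,(\theta R(x))^{-\alpha}.
\]
The corresponding bound is immediate when $R=\infty$.
The eigenvalues of $h(c)$ are algebraic, so by Theorem \ref{thm:baker} the fraction grows at most polynomially in $|\alpha|$.
Such a factor is absorbed by an arbitrarily small change of $\theta$. Hence $K$ preserves the condition (\ref{eq:conv}).
\end{proof}

\subsection{Sufficient conditions for non-resonance}

Fix $i\in\{1,2,3,4\}$, and set $I=\{1,2,3,4\}\setminus\{i\}$.
All exponent vectors $m=(m_1,\dots,m_5)\in\Q^5$ in this subsection satisfy $\sum_jm_j=0$.

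\begin{definition}
We call $m$ {\it admissible} for $i$ if $m_i=m_5\neq0$ and the seven numbers $0$, $\pm m_j$ ($j\in I$) are distinct modulo $m_i\Z$.
\end{definition}

This property is invariant under multiplication by non-zero rational numbers.

\begin{lemma}\label{lem:nonres}
Let $g=(\langle m_j,u_j\rangle)_{j=1}^5$ be a diagonal element of $\Gamma_J$ with $u_j=1$ for $j\in I$.\\
$(i)$ Assume that $J=I$, that $m$ is admissible, that $u_i=u_5$, and that $u_5^4\neq1$. Then $g$ is non-resonant.\\
$(ii)$ Let $\Pi$ be a plane of exponent vectors which contains an admissible vector $m^0$, and on which $m_i-m_5$ is not identically zero.
Then $m^0$ has a conical neighborhood $N$ in $\Pi$ with the following property.
If $J=I$ or $J=I\cup\{i\}$, if $m\in N\setminus\Q m^0$, and if $(u_iu_5)^2\neq1$, then $g$ is non-resonant.
\end{lemma}

\begin{proof}
Let $\mu$ be a monomial fixed by $g$.
For $\nu=1,2$, let $k_j^\nu$ be its total degree in $z_{j,\nu}$ and $dz_{j,\nu}$. Let $k_j^3$ be its degree in $d\overline z_{j,2}$.
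By Lemma \ref{lem:mult}, both vectors $d^\nu=k^\nu-k^3\in\Z^5$ solve
\begin{equation}\label{eq:res}
d\cdot m=0,\qquad|d_j|\leq1\ \ (j\in I),\qquad d_i\geq-1,\qquad d_5\geq0.
\end{equation}
If $d^1=d^2=0$, then $\mu$ is one of the $e_S$.

Suppose that $m$ is admissible. Since $\sum_{j\in I}m_j=-2m_i$, the sums of the $m_j$ over the eight subsets of $I$ are congruent to $0,0,\pm m_j$ modulo $m_i\Z$.
Hence a solution of (\ref{eq:res}) is constant on $I$, say equal to $\delta$, and $d_i+d_5=2\delta$. As $d_i+d_5\geq-1$, we conclude that
\begin{equation}\label{eq:sol}
d_j=\delta\ \ (j\in I),\qquad d_i+d_5=2\delta,\qquad\delta\in\{0,1\}.
\end{equation}

$(i)$ Here $d_i^\nu=k_i^\nu\geq0$, so $\delta=0$ forces $d^\nu=0$.
If exactly $r$ of the vectors $d^1,d^2$ are non-zero, then $g$ multiplies $\mu$ by $u_5^{2r}$. Thus $r=0$.

$(ii)$ For $m$ in a small neighborhood of $m^0$, the numbers $m_i$ and $m_5$ have the same sign and are bounded away from zero.
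So the solutions of (\ref{eq:res}) lie in a finite set independent of $m$.
After shrinking the neighborhood, every solution also satisfies $d\cdot m^0=0$, and hence (\ref{eq:sol}).
It follows that $0=d\cdot m=(d_i-\delta)(m_i-m_5)$.
Since $m\notin\Q m^0$, we have $m_i\neq m_5$. Therefore $d=0$ or $d=(1,1,1,1,1)$.
Suppose that exactly $r\geq1$ of the vectors $d^1,d^2$ are non-zero. Then $k^3=0$, and $g$ multiplies $\mu$ by $(u_iu_5)^r\neq1$, a contradiction.
\end{proof}

\section{Construction of the bases}\label{sec:base}

\subsection{Changing the holonomy of a torus}

Let $i$ and $I$ be as above.
By a {\it torus holonomy} we mean a homomorphism from $\Z^2$ to the diagonal elements of $\Gamma_I$ which, on the blocks in $I$, has phases $1$ and exponents in $10\Z$.

\begin{lemma}\label{lem:seifert}
Let $h,h'$ be torus holonomies, and let $(c,f)$ be a basis of $\Z^2$ with $h(c)=h'(c)$. Set $\Theta=h(f)^{-1}h'(f)$, and assume one of the following:\\
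$(i)$ $\Theta^{10}=1$.\\
$(ii)$ The components of $h(c)$ on the blocks $i$ and $5$ are equal, those of $\Theta$ are inverse to each other, and $\Theta$ is trivial on the other blocks.\\
Then there exist a compact orientable Seifert manifold $M$, whose boundary consists of two copies of $\R^2/\Z^2$ and whose regular fiber is $c$, and a homomorphism $\pi_1(M)\to\Gamma_I$ which restricts to $h$ and $h'$ on these tori.
Its phases on the blocks in $I$ are $1$.
The two inclusions $\R^2/\Z^2\to M$ induce the same isomorphism on rational homology.
Moreover, some class in $H^1(M,\Z/2)$ vanishes on $c$ and on the second torus, but not on the first torus.
\end{lemma}

\begin{proof}
Take the product of a four-holed sphere and a circle, and fill two of its boundary components by solid tori so that
\[
\pi_1(M)=\langle c,f,f',q_1,q_2\mid c\text{ is central},\ q_1^{10}=q_2^{10}=c,\ f'=fq_1q_2^{-1}\rangle.
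\]
The remaining boundary tori have the bases $(c,f)$ and $(c,f')$.
The manifold $M$ is Seifert fibered over an annulus, and $f'=f$ in $H_1(M,\Q)$. This gives the assertion on homology.
The required class modulo $2$ takes the value $1$ on $f,q_1$ and the value $0$ on $c,f',q_2$.

Send $c,f,f'$ to $h(c),h(f),h'(f)$. Choose a diagonal element $g\in\Gamma_I$ with $g^{10}=h(c)$ and with phases $1$ on $I$.
In case $(i)$, send $q_2$ to $g$ and $q_1$ to $\Theta g$.
In case $(ii)$, choose $g$ with equal components on the blocks $i$ and $5$, and let $\sigma$ be the transposition of these blocks.
Send $q_2$ to $g\sigma$ and $q_1$ to $\Theta g\sigma$.
Since $\sigma$ commutes with $g$ and $\sigma\Theta\sigma=\Theta^{-1}$, both elements have square $g^2$.
In each case all the relations hold.
\end{proof}

\subsection{The $3$-manifolds $B_k$}

For each $k\geq1$ we define an index $i=i_k$ and two torus holonomies $h_k^-,h_k^+$. We write $I_k=\{1,2,3,4\}\setminus\{i_k\}$.

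For $k=1,2,3$, the exponents $(m_1,\dots,m_4)$ of $h_k^\pm(a,b)$ are ten times the vector in the third column below, and $m_5=-(m_1+\dots+m_4)$.
\[
\begin{array}{c|c|l|l|l|l}
 &i&\text{exponents}/10&c^\pm&m^0&\text{residues}\\ \hline
h_1^-&2&(28b,7a,8a,9a)&(28,-31)&(-31,7,8,9)&-3,1,2\\
h_1^+&2&(28b,32b,8a,9a)&(92,-17)&(-119,-136,184,207)&17,48,-65\\
h_2^-&3&(14b,16b,8a,9a)&(6,-5)&(-35,-40,24,27)&-11,8,3\\
h_2^+&3&(14b,16b,18b,9a)&(22,-3)&(-7,-8,-9,33)&2,1,-3\\
h_3^-&4&(7b,8b,9b,9a)&(4,-3)&(-7,-8,-9,12)&5,4,3\\
h_3^+&4&(7a,8a,9a,56b)&(14,-3)&(7,8,9,-12)&-5,-4,-3
\end{array}
\]
Let $\omega$ be a primitive fifth root of unity. The phases are $1$ on $I_k$, and
\[
(u_i,u_5)=((-1)^b,\omega^a)\ \text{ for }h_k^-,\qquad(u_i,u_5)=(1,\omega^a)\ \text{ for }h_k^+.
\]
The data for $k+3$ are obtained from those for $k$ by renaming the blocks $1,2,3,4$ as $4,1,2,3$. Then
\begin{equation}\label{eq:match}
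i_k\equiv k+1\pmod4,\qquad h_k^+(a,b)=h_{k+1}^-(a,2b)
\end{equation}
for every $k$.

The last three columns record the following facts.
The primitive vector $c^\pm$ spans the kernel of the linear form $m_i-m_5$.
The exponents of $h_k^\pm(c^\pm)$ are a positive multiple of a vector $m^0$, whose first four entries are listed.
The last column gives the residues of $m_j^0$ ($j\in I_k$) modulo $m_i^0$.
In each row their absolute values are distinct, non-zero, and smaller than $|m_i^0|/2$. Hence $m^0$ is admissible.

Define the linear form $\ell$ on $\Z^2$ by $\ell=b$ in the case of $h_k^-$ with $3\mid k$, and by $\ell=a$ in all other cases. By the table, $\ell(c^\pm)\not\equiv0\pmod5$.
Let $\overline h{}_k^\pm$ be obtained from $h_k^\pm$ by replacing both $m_i$ and $m_5$ by their mean, and both $u_i$ and $u_5$ by $\omega^\ell$.

\begin{lemma}\label{lem:cob}
One can pass from $h_k^\pm$ to $\overline h{}_k^\pm$ by three applications of Lemma \ref{lem:seifert}, in each of which the holonomy of the fiber is non-resonant in $\Gamma_{I_k}$.
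The first fiber $c_1$ is congruent to $(1,1)$ modulo $2$, and $h_k^\pm(2c_1)$ is non-resonant in $\Gamma_{\{1,2,3,4\}}$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:nonres} $(ii)$ to the plane of exponents of $h_k^\pm$.
We obtain a narrow open cone in $\R^2$, next to the ray through $c^\pm$, whose integral points have exponents in $N\setminus\Q m^0$.
This cone contains a primitive vector $c_1\equiv(1,1)\pmod{10}$. Indeed, one may apply to $(1,1)$ a large power of a transvection, congruent to the identity modulo $10$, along an integral vector of the cone.
Complete $c_1$ to a basis $(c_1,c_2)$ of $\Z^2$. After adding a suitable large multiple of $c_1$ to $c_2$, we may assume that $c_2$ lies in the cone and that $\ell(c_2)\not\equiv0\pmod5$.

Let $h''$ have the exponents of $h_k^\pm$ and the phases of $\overline h{}_k^\pm$. Define $h'$ by $h'(c_1)=h_k^\pm(c_1)$ and $h'(c_2)=h''(c_2)$.
By Lemma \ref{lem:seifert} $(i)$, we pass from $h_k^\pm$ to $h'$ with fiber $c_1$, and from $h'$ to $h''$ with fiber $c_2$.
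By Lemma \ref{lem:seifert} $(ii)$, we pass from $h''$ to $\overline h{}_k^\pm$ with fiber $c^\pm$.

For $h_k^\pm(c_1)$, $h''(c_2)$ and $h_k^\pm(2c_1)$, the product $u_iu_5$ equals $\pm\omega$, $\omega^{2\ell(c_2)}$ and $\omega^2$ respectively. So Lemma \ref{lem:nonres} $(ii)$ applies to these three elements.
Lemma \ref{lem:nonres} $(i)$ applies to $h''(c^\pm)$.
\end{proof}

Let $C_k^\pm$ be the union of these three Seifert manifolds. We call its boundary torus with holonomy $h_k^\pm$ {\it outer}, and the other one {\it inner}.
Take copies $T_k^\pm$ of $\R^2/\Z^2$, and consider the collars
\[
T_k^-\times[-1,1],\qquad T_k^+\times[2,3]
\]
with the holonomies $h_k^-$ and $h_k^+$.
Attach $C_k^-$ to $T_k^-\times\{1\}$ and $C_k^+$ to $T_k^+\times\{3\}$ along their outer tori. We complete these two pieces to a connected manifold $B_k$ as follows.

If $3\nmid k$, then $\overline h{}_k^-=\overline h{}_k^+$, and we identify the two inner tori.

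If $3\mid k$, then
\[
\overline h{}_k^-(a,b)=g^b,\qquad\overline h{}_k^+(a,b)=g^a
\]
for a single element $g$. For $k=3$ its exponents are $10\cdot(7,8,9,-12,-12)$, and $u_i=u_5=\omega$. It is non-resonant by Lemma \ref{lem:nonres} $(i)$.
We make two additions.
\begin{itemize}
\item Let $P$ be a pair of pants. Give $P\times S^1$ the holonomy which is trivial on $\pi_1(P)$ and equals $g$ on $S^1$.
Glue two of its boundary tori to the inner tori of $C_k^-$ and $C_k^+$.
On the first, $S^1$ corresponds to $(0,1)$ and the boundary circle of $P$ to $(1,0)$. On the second, these roles are exchanged.
The third boundary torus remains free.
\item Attach another copy of $C_k^-$ to $T_k^-\times\{-1\}$ along its outer torus. Fill its inner torus by a solid torus with meridian $(1,0)$, fibered by the circles of class $(0,1)$.
\end{itemize}

In both cases the pieces are arranged along a tree. Thus $B_k$ is a compact orientable $3$-manifold whose boundary contains $T_k^+\times\{2\}$, and the holonomies define a homomorphism $\pi_1(B_k)\to\Gamma_{I_k}$ with phases $1$ on $I_k$.

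\begin{lemma}\label{lem:B}
The manifold $B_k$ has the following properties:\\
$(i)$ $H_*(T_k^+,\Q)\to H_*(B_k,\Q)$ is bijective. Under this identification, the map $H_1(T_k^-,\Q)\to H_1(B_k,\Q)$ is the identity of $\Q^2$ if $3\nmid k$, and is $(a,b)\mapsto(b,0)$ if $3\mid k$.\\
$(ii)$ There exist classes $\eta_k^\pm\in H^1(B_k,\Z/2)$ which restrict to $a+b$ on $T_k^\pm$ and to $0$ on $T_k^\mp$.\\
$(iii)$ There exist finite radii over $B_k$ for which the interior of $B_k$ and the two open collars satisfy the hypothesis of Proposition \ref{prop:model}.
The same holds for every positive constant multiple of these radii.
\end{lemma}

\begin{proof}
$(i)$ Each $C_k^\pm$ behaves in rational homology as the product of a torus and an interval. This settles the case $3\nmid k$.
If $3\mid k$, the Mayer--Vietoris sequence shows that $B_k$ behaves as $P'\times S^1$, where $P'$ is the annulus obtained by filling the first boundary circle of $P$. The assertion follows.

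$(ii)$ Take the class of Lemma \ref{lem:seifert} on each Seifert piece adjacent to the collar of $T_k^\pm$.
On the outer torus it is the non-zero class which vanishes on $c_1\equiv(1,1)$, namely $a+b$.
It vanishes on the other boundary torus of the piece, so it extends by zero over the remaining pieces.

$(iii)$ Consider the vector $\log R\in\R^4$. The equivariance of the radii is an affine condition on it.
On the two collars, and on a small collar of every gluing torus, take $\log R$ to be the equivariant linear function on the universal covering $\R^2$ of the torus.
This satisfies (\ref{eq:adapted}) for every linear circle action.
Extend it equivariantly by a partition of unity.

Each Seifert piece, including $P\times S^1$ and the solid torus, carries a circle action $\phi_t$ which is linear on its collars. On such a piece, replace $\log R(x)$ by
\[
\int_0^1\bigl(\log R(\phi_tx)-t\log|h(c)|\bigr)\,dt,
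\]
where $\log|h(c)|$ is the vector of the $\log|h(c)_{j,\nu}|$.
The integrand has period $1$ in $t$, so the new radii satisfy (\ref{eq:adapted}). They are equivariant because $h(c)$ is central, and they are unchanged on the collars.
The Seifert pieces, enlarged by the adjacent open collars, now form a cover by good sets. Their intersections are collars, which are good as well.
\end{proof}

\subsection{The $4$-manifolds $D_k$ and the developing maps}

Set
\[
D_k=\bigl(\R^2\times[-1,1]\times[-3,3]\bigr)\big/\Z^2,\qquad(a,b)\cdot(\tau,s,v)=(\tau+(a,b),\,s,\,(-1)^bv).
\]
We give it the holonomy $h_{k+1}^-$, regarded as a homomorphism to $\Gamma_{\{1,2,3,4\}}$. Let $m_j(\tau)$ denote the linear extensions to $\R^2$ of its exponents.

The part $\{|v|\leq1\}$ of $D_k$ is an interval bundle over the collar $T_{k+1}^-\times[-1,1]$, with fiber coordinate $v$.
The part $\{|v|\geq2\}$ is $\R^2/(\Z\times2\Z)\times[-1,1]\times[2,3]$.
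We identify $T_k^+$ with $\R^2/(\Z\times2\Z)$ by $(a,b)\mapsto(a,2b)$.
Then the second part is an interval bundle over the collar $T_k^+\times[2,3]$, with fiber coordinate $s$. By (\ref{eq:match}), these identifications respect the holonomies.

\begin{lemma}\label{lem:dev}
There exist developing maps $\dev_k\colon\widetilde B_k\to\R^{I_k}$, signs $\epsilon_k$, and developing maps $\widetilde D_k\to\R^4$ given by
\begin{align}
(y_j)_{j\in I_{k+1}}&=\dev_{k+1}(\tau,s),& y_{i_{k+1}}&=v\,\rho^{m_{i_{k+1}}(\tau)}&&\text{for }|v|\leq1,\label{eq:dev1}\\
(y_j)_{j\in I_k}&=\dev_k(\tau,v),& y_{i_k}&=\epsilon_k\,s\,\rho^{m_{i_k}(\tau)}&&\text{for }2\leq v\leq3.\label{eq:dev2}
\end{align}
\end{lemma}

\begin{proof}
The flat bundle with fiber $\R^{I_k}$ over $B_k$ has positive diagonal holonomy, so it is trivial as a vector bundle.
The tangent bundle of the orientable $3$-manifold $B_k$ is also trivial. Choose an isomorphism $F_k$ between them.

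Adding the fiber directions as in (\ref{eq:dev1}) and (\ref{eq:dev2}), we obtain from $F_{k+1}$ and $F_k$ isomorphisms from $TD_k$ to the flat bundle with fiber $\R^4$, over $\{|v|\leq1\}$ and over $\{|v|\geq2\}$.
The region between these parts is $T_k^+\times[-1,1]\times[1,2]$. Across it, the two isomorphisms differ by a homotopy class of maps $T_k^+\to{\rm GL}_4(\R)$.
Choose $\epsilon_k$ so that the determinant is positive.
The group ${\rm GL}_4^+(\R)$ has $\pi_1=\Z/2$ and $\pi_2=0$. So the only obstruction to joining the two isomorphisms is a class $o_k\in H^1(T_k^+,\Z/2)$.

Since $B_k$ has the homotopy type of a $2$-complex, each class $\eta_k^\pm$ is induced by a map $B_k\to{\rm SO}(3)$, by which we may twist $F_k$.
Twisting $F_k$ by $\eta_k^+$ adds $a+b$ to $o_k$. Twisting $F_{k+1}$ by $\eta_{k+1}^-$ adds $a+2b=a$ to $o_k$.
Neither operation changes $o_l$ for $l\neq k$. As $a+b$ and $a$ generate $H^1(T_k^+,\Z/2)$, we can arrange that every $o_k$ vanishes.

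The manifold $B_k$ is connected and has non-empty boundary, so it has a handle decomposition without $3$-handles.
Theorem \ref{thm:imm} gives a developing map $\dev_k$ whose differential is homotopic to $F_k$.
Now (\ref{eq:dev1}) and (\ref{eq:dev2}) define equivariant immersions over the two parts of $D_k$. Since $o_k=0$, their differentials extend to a bundle isomorphism over $D_k$.
Finally, $D_k$ is obtained from the two parts by attaching one handle of index $d+1\leq3$ for each $d$-cell of $T_k^+$.
A second application of Theorem \ref{thm:imm} completes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:main} and its corollary}\label{sec:proof}

\subsection{Gluing the models}

Let $U_k$ be the model over the interior of $B_k$, with $J=I_k$ and with the radii of Lemma \ref{lem:B} $(iii)$ multiplied by a constant $\delta_k>0$.
Let $E_k^-$ and $E_k^+$ be its parts over $T_k^-\times(-1,1)$ and $T_k^+\times(2,3)$.
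Let $W_k$ be the model over the interior of $D_k$, with $J=\{1,2,3,4\}$ and with infinite radii.

We define a map $E_k^+\to W_k$ as follows.
Keep the base coordinates $(\tau,v)$ and all blocks other than the $i_k$-th. Project the $i_k$-th block from $V$ to $G$. Determine $s$ from $y_{i_k}={\rm Im}\,z_{i_k,1}$ by (\ref{eq:dev2}).
This rule is equivariant.
The closed collar is compact, so for small $\delta_k$ the polydiscs in the $i_k$-th block inject into $G$, and $|s|<1$ on them.
We thus obtain an open embedding which is the identity in the local coordinates $z_{j,\nu}$.
In the same way, (\ref{eq:dev1}) defines an open embedding $E_{k+1}^-\to W_k$ with image over $\{|v|<1\}$, if $\delta_{k+1}$ is small.
Each $\delta_k$ is subject to at most two such conditions, and we fix it accordingly.

Let $X$ be obtained by gluing the sequence
\begin{equation}\label{eq:chain}
U_1,\ W_1,\ U_2,\ W_2,\ U_3,\ \dots
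\end{equation}
along these embeddings. The two gluing regions in each member are disjoint. Hence only consecutive members meet, and
\[
U_k\cap W_k=E_k^+,\qquad W_k\cap U_{k+1}=E_{k+1}^-.
\]

\begin{lemma}\label{lem:haus}
$X$ is a connected complex manifold of dimension $10$ with an affine atlas.
\end{lemma}

\begin{proof}
Only the Hausdorff property needs an argument. It suffices to show that the graph of each gluing map is closed.
Consider a sequence in $E_k^+$ which converges both in $U_k$ and in $W_k$.
The limit of its coordinate $v$ is not $2$, because $T_k^+\times\{2\}\subset\partial B_k$. It is not $3$, because $\{v=3\}\subset\partial D_k$.
So the limit in $U_k$ belongs to $E_k^+$, and the two limits correspond to each other.
For a sequence in $E_{k+1}^-$, convergence in $W_k$ shows that the limit of $s$ lies in $(-1,1)$, and we conclude in the same way.
\end{proof}

\subsection{Computation of the cohomology}

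\begin{proof}[Proof of Theorem \ref{thm:main}]
The assertion $(ii)$ is contained in Lemma \ref{lem:haus}. We prove $(i)$.
Let $\mathcal{E}_k$ be the exterior algebra on the three generators $e_j$ ($j\in I_k$), of bidegree $(2,1)$.
On $B_k$ all the local systems $\mathcal{L}_S$ are trivial. By Lemma \ref{lem:B} $(iii)$ and Proposition \ref{prop:model}, we have isomorphisms of algebras
\[
H(U_k)\cong H^*(B_k,\C)\otimes\mathcal{E}_k,\qquad H(E_k^\pm)\cong H^*(T_k^\pm,\C)\otimes\mathcal{E}_k.
\]
They are compatible with restriction. So $H(U_k)\to H(E_k^+)$ is bijective by Lemma \ref{lem:B} $(i)$.

Next, let $c_1$ be the vector given by Lemma \ref{lem:cob} for $h_{k+1}^-$.
The translations $\tau\mapsto\tau+2tc_1$ define an action of $\R/\Z$ on $D_k$, for which the interior of $D_k$ is good.
The manifold $D_k$ retracts by deformation onto $T_{k+1}^-$.
If $i_{k+1}\in S$, then $\mathcal{L}_S$ has monodromy $(-1)^b$. A non-trivial local system of rank one on a torus has no cohomology.
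The other $\mathcal{L}_S$ are trivial. Proposition \ref{prop:model} therefore gives
\[
H(W_k)\cong H^*(T_{k+1}^-,\C)\otimes\mathcal{E}_{k+1},
\]
and $H(W_k)\to H(E_{k+1}^-)$ is bijective.

Thus Lemma \ref{lem:chain} applies to the chain (\ref{eq:chain}). It shows that $H(X)\cong\varprojlim H(U_k)$, where the transition maps are the algebra homomorphisms
\[
r_k\colon H(U_{k+1})\to H(E_{k+1}^-)\cong H(W_k)\to H(E_k^+)\cong H(U_k).
\]
The algebra $H(U_{k+1})$ is generated by the $e_j$ ($j\in I_{k+1}$) and by $H^1(B_{k+1},\C)$. We follow these two kinds of generators.

If $j\in I_{k+1}\cap I_k$, then $r_k(e_j)=e_j$. The remaining index in $I_{k+1}$ is $j=i_k$.
On $E_k^+$, this block is not divided by $\Lambda$, and
\[
e_j=\delbar\bigl(\overline z_{j,2}\,dz_{j,1}\wedge dz_{j,2}\bigr).
\]
The form in parentheses is invariant under $h_k^+$, because $\rho|\zeta|^2=1$ and the phase on this block is $1$.
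So it is globally defined on $E_k^+$, and $r_k(e_{i_k})=0$.
By (\ref{eq:match}), $i_k$ runs cyclically through $1,2,3,4$. Hence any four consecutive transition maps annihilate every $e_j$.

On $H^1(B_{k+1},\C)$, the map $r_k$ is dual to the composition
\[
H_1(T_k^+)\to H_1(T_{k+1}^-)\to H_1(B_{k+1})\cong H_1(T_{k+1}^+),
\]
taken with complex coefficients. By Lemma \ref{lem:B} $(i)$, this composition is
\[
(a,b)\mapsto(a,2b)\ \text{ if }3\nmid k+1,\qquad(a,b)\mapsto(2b,0)\ \text{ if }3\mid k+1.
\]
Among any six consecutive maps, two are of the second kind. The earlier one has image in $\{b=0\}$. The maps of the first kind preserve this line, and the later one annihilates it.

Consequently $r_k\circ\dots\circ r_{k+5}$ annihilates all the generators, and so vanishes in every bidegree other than $(0,0)$.
In bidegree $(0,0)$ it is the identity of $\C$. Therefore $H(X)=H^{0,0}(X)=\C$.
\end{proof}

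\begin{proof}[Proof of Corollary \ref{cor:main}]
Consider $X\times\C^{n-10}$.
By the Dolbeault lemma on $\C^{n-10}$, its Dolbeault cohomology is computed by the completed tensor product of the Dolbeault complex of $X$ with the space of holomorphic forms on $\C^{n-10}$.
The completed tensor product with a nuclear Fr\'echet space preserves exact sequences of Fr\'echet spaces \cite{G}. Hence $X\times\C^{n-10}$ is Dolbeault acyclic.
It is not Stein, since holomorphic functions do not separate the points of $X\times\{0\}$.
\end{proof}

\section{Discussions}\label{sec:disc}

Every finite initial part of the chain (\ref{eq:chain}) has $\sum_q(-1)^q\dim H^{0,q}=0$, whereas this sum is $1$ for $X$.
The passage to an infinite union is therefore an essential part of the construction.

The dimension ten arises as follows.
Three blocks provide the three real directions which the Seifert manifolds require.
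A fourth block is the one whose holonomy is being changed. The fifth is its partner under the transposition in Lemma \ref{lem:seifert}.
We do not claim that ten is optimal.

\begin{question}
What is the smallest dimension of a Dolbeault acyclic manifold which is not Stein?
\end{question}

The tori $\mathbb{T}$ on which the construction is based prevent the existence of a K\"ahler metric.

\begin{proposition}
The manifold $X$ constructed in \S\ref{sec:proof} satisfies $H^r(X,\C)=0$ for $r\geq1$, and it is not K\"ahler.
\end{proposition}

\begin{proof}
The first assertion follows from Theorem \ref{thm:main} $(i)$ and the Fr\"olicher spectral sequence.
Thus a K\"ahler form $\Omega$ on $X$ would be exact. Its product with the closed form $d\,{\rm Re}\,z_1$ would then have integral zero over a copy of $\mathbb{T}$ in $U_1$.
This is impossible, because the kernel of $d\,{\rm Re}\,z_1$ on $\mathbb{T}$ is a field of complex lines, on which $\Omega$ is positive.
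\end{proof}

\begin{question}
Is every Dolbeault acyclic K\"ahler manifold Stein?
\end{question}

\end{document}
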